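\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\rs}{\mathrm{s}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\title[Vortex rings with prescribed streamline topology]{Smooth Vortex Rings with prescribed streamline topology for the Incompressible Euler Equations in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
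We study which streamline patterns can occur inside a steady vortex ring, a question that goes back to Moffatt's work on magnetic relaxation. We prove that every generic Morse function on the disc is, after a smooth change of variables, the Stokes stream function of a smooth travelling vortex ring without swirl, with finite energy and compactly supported vorticity. If swirl is allowed, the ring can be made stationary. Thus every generic nesting of islands and separatrices occurs, with arbitrary fluxes and without vortex sheets. The proof glues thin, partially shielded vortices to a uniform stream, one for each extremum.
\end{abstract}

\maketitle

\section{Introduction}

An ideal fluid of unit density filling the whole space obeys the Euler equations
\begin{equation}\label{euler}
\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u+\nabla\mathbf p=0,\qquad \nabla\cdot\mathbf u=0\qquad\text{in }\R^3\times\R.
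\end{equation}
A \emph{steady vortex ring} is an axisymmetric solution of \eqref{euler} with compactly supported vorticity which translates along its axis without change of shape. This paper is concerned with the topology of the streamlines of such solutions.

The classical examples are Hill's spherical vortex \cite{Hill}, the nearby rings of Norbury \cite{Norbury} and the thin rings of Fraenkel \cite{Fraenkel}. General existence theories were developed in \cite{FB,FT,AS,dVVS}, and in \cite{Turkington} for rings with swirl. Recent advances include the global continuation of Norbury's family \cite{QZ}, its smooth approximation \cite{RS}, and the classification of the region of fluid carried by a ring \cite{CJS}. In the classical examples the closed streamlines form a single family around one centre. Solutions with several cores were found in \cite{Buffoni,ALW}, but their streamline pattern is not prescribed.

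Following ideas of Arnold \cite{Arnold}, Moffatt \cite{Moffatt1} proposed that steady Euler flows of arbitrarily complex topology can be obtained by relaxing a magnetic field. In \cite{Moffatt2} he applied this argument to vortex rings, and inferred that there should be a ring for each prescribed streamline topology. The argument does not produce smooth flows. The relaxed field may have tangential discontinuities, and hyperbolic points are the typical places where these are expected to form, see \cite{VMRL}. This leaves the following question: \emph{which streamline patterns occur in smooth steady vortex rings?}

Related problems have both negative and positive answers. Obstructions to the existence of smooth steady flows in a given topological class were found in \cite{GK,IK,EP2}. General realisation theorems are available if one is free to choose the Riemannian metric \cite{IK,Cardona}. In Euclidean space, Enciso and Peralta-Salas \cite{EP1} realised all knots and links as vortex tubes of Beltrami fields, which have infinite energy. Gavrilov's compactly supported flows \cite{Gavrilov} are built on a single family of nested tori.

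\subsection{Setting of the problem}
Let $(r,\theta,z)$ be cylindrical coordinates, and write $x=(r,z)$ for the points of the half-plane $\Pi=\{r>0\}$. For a ring travelling with velocity $We_z$, the velocity in the moving frame is independent of time and has the form
\begin{equation}\label{vel}
\mathbf v=\mathbf u-We_z=\frac1r\big(-\partial_z\Psi\,e_r+F\,e_\theta+\partial_r\Psi\,e_z\big).
\end{equation}
Here $\Psi$ is the \emph{Stokes stream function}, defined up to a constant, and $F$ is the \emph{swirl}. The level curves of $\Psi$ are the meridional streamlines, and the flux between two stream surfaces is $2\pi$ times the difference of the values of $\Psi$.

Let $D\subset\R^2$ be the closed unit disc. We call $\phi\in C^\infty(D)$ \emph{admissible} if
\begin{itemize}
\item $\phi=0$ on $\partial D$, with negative outer normal derivative;
\item the critical points of $\phi$ are nondegenerate, and its critical values are nonzero and distinct.
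\end{itemize}
The second condition is open and dense among functions satisfying the first. The sign in the first condition is a normalisation, since $-\mathbf v$ is steady whenever $\mathbf v$ is. An admissible function may have any number of maxima, minima and saddles, and it may change sign.

\subsection{Statement of the main results}
Our first result shows that there is no restriction on the pattern.

\begin{theorem}\label{thm1}
Let $\phi$ be admissible and $W>0$. Then \eqref{euler} has a smooth, axisymmetric solution without swirl and of finite energy, travelling with velocity $We_z$, with the following property. There are a smooth closed disc $\Omega\subset\Pi$ and a diffeomorphism $\Theta:D\to\Omega$ such that, for a suitable choice of the additive constant in $\Psi$,
\[
\Psi\circ\Theta=\phi .
\]
The vorticity has compact support inside the solid torus generated by $\Omega$. Outside $\Omega$ the function $\Psi$ has exactly one critical point, which is a saddle.
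\end{theorem}

With swirl, the same construction gives solutions that are stationary in the laboratory frame.

\begin{theorem}\label{thm2}
Let $\phi$ be admissible. Then \eqref{euler} has a smooth, axisymmetric, time-independent solution of finite energy such that $\Psi\circ\Theta=\phi$ for a diffeomorphism $\Theta$ of $D$ onto a smooth closed disc $\Omega\subset\Pi$. The vorticity has compact support inside the solid torus generated by $\Omega$, and $\Psi$ has no critical point outside $\Omega$.
\end{theorem}

Some comments on the scope of these results are in order.

\begin{remark}
We are not aware of an earlier realisation of all generic patterns by smooth solutions of finite energy in Euclidean space. The theorems prescribe the whole foliation of $\Omega$ together with all the fluxes. They do not prescribe the volumes enclosed by the stream surfaces, which Moffatt calls the signature: $\Theta$ does not preserve volume, and our cells have very different sizes. The volume-preserving form of the problem in \cite{Moffatt2} is not addressed here.
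\end{remark}

\begin{remark}
Reading $\mathbf v$ as a magnetic field, Theorem \ref{thm1} gives smooth magnetostatic equilibria in a uniform applied field, with compactly supported current and an arbitrary generic arrangement of magnetic axes and separatrices. None of the separatrices carries a current sheet.
\end{remark}

\begin{remark}
The self-induced motion of a ring is essential for the construction. The planar analogue with point vortices fails already for one maximum, one minimum and one saddle. Indeed, place vortices of strengths $\kappa_1>0$ and $-\kappa_2<0$ at the points $\Xi(t)$ and $\Xi(0)$ of a simply connected domain, where $\Xi$ is a conformal map from the unit disc and $0<t<1$. If the stream function is positive near the boundary, then $\kappa_2/\kappa_1\le(1-t)/(1+t)$. If the negative vortex is at rest, then
\[
\kappa_1(1-t^2)/t=\kappa_2\,|\Xi''(0)/2\Xi'(0)|\le2\kappa_2
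\]
by Bieberbach's inequality. Together these give $(1+t)^2\le2t$, which is false.
\end{remark}

\subsection{Reduction of the problem}\label{reduction}
The azimuthal vorticity $\omega$ determines the stream function through
\begin{equation}\label{green}
\Psi=k-\frac W2r^2+\int_\Pi G(\cdot,x')\,\omega(x')\dd x',\qquad
G(x,x')=\frac{\sqrt{rr'}}{2\pi}\,\mathcal G\Big(\frac{|x-x'|^2}{rr'}\Big),
\end{equation}
where $k$ is a constant and
\[
\mathcal G(s)=\int_0^\pi\frac{\cos\theta\dd\theta}{\sqrt{2-2\cos\theta+s}},
\]
see \cite[Section 2]{GS}. Suppose that $\omega,F\in C_c^\infty(\Pi)$, and that near each point $F=F(\Psi)$ and
\begin{equation}\label{hicks}
r\omega=-r^2H'(\Psi)+F(\Psi)F'(\Psi)
\end{equation}
for smooth functions $H,F$ of one variable. Then $\mathbf v\times\curl\mathbf v=\nabla H(\Psi)$ locally. This field is therefore curl-free, and hence a gradient, in $\R^3$. So $\mathbf v$ is a steady solution of \eqref{euler}. Moreover $\mathbf u$ is smooth and decays like $|x|^{-3}$, so it has finite energy. As in \cite{EH}, the functions in \eqref{hicks} may differ from one region to another.

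We solve \eqref{hicks} by adding one vortex at a time. A thin ring of very small circulation, placed on a given streamline, creates one saddle and one extremum. It stays in place if its self-induced velocity cancels the ambient one. By Kelvin's formula this velocity can be tuned through the size of the core (see \cite{Fraenkel,Saffman}), but for an ordinary core that also fixes the value of $\Psi$ at the extremum. We therefore surround the core by a distant annulus of opposite vorticity, which reduces the circulation by a factor $K>1$. If $\Psi$ varies by $p$ outside the annulus and by $q$ inside it, then at leading order, for a ring of radius $a$,
\[
\text{height of the extremum above the saddle}=p+q,\qquad \text{self-induced speed}=\frac{p+Kq}{2a^2}.
\]
The height and the speed can now be chosen separately.

\begin{remark}
The splitting into inner and outer problems is a simple form of the gluing method of \cite{DDMW}. Nonlinearities that vanish below a threshold, so that the cores interact only through a linear problem, are used for instance in \cite{SVS,AM}. As in \cite{AM}, we allow the radial part of the inner correction to grow logarithmically. The nondegeneracy argument is of the type found in \cite{DY}.
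\end{remark}

\subsection{Notation}
We write $B_\rho(P)$ for the open disc of centre $P$ and radius $\rho$, and $B_\rho=B_\rho(0)$. The planar Newtonian potential is
\[
Nw(y)=-\frac1{2\pi}\int_{\R^2}\log|y-y'|\,w(y')\dd y',
\]
where $w$ is extended by zero if necessary. All stream functions and vorticities below are even in $z$, and all functions of the inner variable $y=(y_1,y_2)$ are even in $y_2$. The letter $C$ denotes constants that do not depend on the small parameter $\kappa$ under consideration.

\subsection{Structure of the paper}
Section \ref{sec2} decomposes the pattern of $\phi$ into elementary pieces. Section \ref{sec3} chooses the nonlinearities and solves the two inner problems. Section \ref{sec4} describes one shielded vortex in a given background, and Section \ref{sec5} assembles the vortices into a family of approximate solutions. In Section \ref{sec6} we find an exact solution in this family and prove Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{sec7}.

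\section{Decomposition of the Reeb Tree}\label{sec2}

The \emph{Reeb tree} of an admissible function is the space of connected components of its level sets, each labelled by the value of the function. It is a tree because every closed curve separates the disc. The boundary gives a vertex of degree one, called the root. Each extremum gives a vertex of degree one, and each saddle a vertex of degree three. The label is strictly monotone on every edge, and at a saddle two edges go up and one goes down, or the other way round.

We use the same terminology for $C^2$ Morse functions on a disc or an annulus that are constant on each boundary curve. We also use the standard fact that, if the critical values are distinct, a $C^2$-small perturbation changes the labels slightly and leaves the tree unchanged.

The first lemma is classical, see for instance \cite{Nicolaescu}. We recall the argument.

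\begin{lemma}\label{equiv}
If two admissible functions $\phi,\tilde\phi$ have the same labelled Reeb tree, then $\tilde\phi\circ\Theta=\phi$ for a diffeomorphism $\Theta$ of $D$.
\end{lemma}

\begin{proof}
Cut both discs along corresponding level curves close to each vertex. By the Morse lemma, the piece containing an extremum is a standard disc. The piece containing a saddle is a Morse chart with two bands attached, on which the function is a projection. By orientability, the way the bands are attached is determined by whether two boundary circles lie above the saddle or below it.

Corresponding pieces are therefore identified by orientation-preserving diffeomorphisms that carry one function to the other. The half-turn of a Morse chart exchanges the two circles lying on the same side, so the identifications can be chosen to match the edges of the tree. The remaining pieces are cylinders on which the function is a projection. The identifications extend over them, because any two orientation-preserving diffeomorphisms of the circle are isotopic.
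\end{proof}

The next lemma gives the order in which the vortices will be added.

\begin{lemma}\label{tree}
Let $\phi$ be admissible with $n$ extrema. There are labelled trees $T_1,\dots,T_n$, where $T_n$ is the Reeb tree of $\phi$, with the following properties. The tree $T_1$ is a single edge from the root to a vertex with label $b_1^*>0$. For $j\ge2$, the tree $T_j$ is obtained from $T_{j-1}$ by attaching a new edge, ending at a vertex with label $b_j^*$, to the interior point with label $s_j^*$ of some edge $e_j$.
\end{lemma}

\begin{proof}
If there is a saddle, choose one farthest from the root. Two of its three edges end at extrema, and two of its three edges leave it in the same direction. Hence some edge has both properties, and we delete it. The two remaining edges leave the saddle in opposite directions, so they merge into one monotone edge. We repeat this until no saddle is left. The edge at the root goes up throughout, so $b_1^*>0$.
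\end{proof}

From now on $\phi$ is fixed. We choose any number $s_1^*<\min\phi$ and set
\begin{equation}\label{eta}
\mathcal V=\{0\}\cup\{s_j^*,b_j^*:1\le j\le n\},\qquad
\eta=\tfrac1{10}\min_{c\ne c'\in\mathcal V}|c-c'|,\qquad
M=\diam\mathcal V+2\eta .
\end{equation}
The $2n+1$ numbers listed in $\mathcal V$ are distinct.

\section{Choice of Nonlinearities and Inner Theory}\label{sec3}

Fix $K>1$. We choose two smooth radial profiles on $\R^2$, one for the \emph{core} and one for the \emph{shield}.
\begin{itemize}
\item The function $\bar w^\rc$ is positive in $B_1$ and zero outside. It is constant near the origin, it equals $e^{-1/(1-|y|)}$ for $|y|<1$ close to $1$, and $\int\bar w^\rc=2\pi K$.
\item The function $\bar w^\rs\le0$ is supported in $\{1\le|y|\le2\}$, and $\int\bar w^\rs=2\pi(1-K)$.
\end{itemize}
Define
\[
U^\rc=N\bar w^\rc,\qquad U^\rs=-K\log|y|+N\bar w^\rs .
\]
Both functions are radial, with negative derivative in $\rho=|y|>0$. We have $U^\rc=-K\log\rho$ for $\rho\ge1$, and $U^\rc$ has a nondegenerate maximum at the origin. The quantity $-\rho\,(U^\rs)'$ decreases from $K$ for $\rho\le1$ to $1$ for $\rho\ge2$.

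Hence there are smooth functions $f,g$ on $\R$ such that
\[
\bar w^\rc=f(U^\rc),\qquad \bar w^\rs=g(U^\rs).
\]
Here $g$ has compact support, while $f$ vanishes on $(-\infty,0]$, is positive on $(0,\infty)$ and is constant for large arguments. We write $\mathsf f(t)=\int_0^tf$.

The function $\sqrt{\mathsf f}$ is smooth. Indeed, for small $t>0$ we have $|f^{(m)}(t)|\le C_mt^{-2m}f(t)$, and therefore $\mathsf f(t)\ge\int_{t-t^2}^tf\ge C^{-1}t^2f(t)$. Each derivative of $\sqrt{\mathsf f}$ is thus bounded by a negative power of $t$ times $\sqrt{\mathsf f}$, and tends to zero as $t\to0$.

The inner problems are posed on the sets
\[
D^\rc=\overline{B_2},\qquad D^\rs=\overline{B_3}\setminus B_{1/2}.
\]
In the next statement $h$ represents the influence of the rest of the flow, and $\mu$ the curvature of the ring. The number $\beta$ is a multiplier.

\begin{prop}\label{inner}
There are $d_0,C_0>0$ such that the following holds whenever $|\mu|<d_0$ and $\|h\|_{C^1}<d_0$.
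\begin{enumerate}[label=\textup{(\alph*)}]
\item If $h\in C^1(D^\rc)$, there are $v\in C^1(D^\rc)$ and $\beta\in\R$ such that, with
\[
w=\mathcal T^\rc(h,\mu):=\Big(1+\mu y_1+\beta\,\frac{y_1(2+\mu y_1)}{2(1+\mu y_1)}\Big)f(v),
\]
the function $v-Nw-h$ is constant. Moreover $v(0)>0$, and $v<0$ near $\partial D^\rc$.
\item If $h\in C^1(D^\rs)$, there is $v\in C^1(D^\rs)$ such that, with
\[
w=\mathcal T^\rs(h,\mu):=(1+\mu y_1)\,g(v),
\]
the function $v+K\log|y|-Nw-h$ is constant. Moreover $v>\max\supp g$ near the inner circle, and $v<\min\supp g$ near the outer circle.
\end{enumerate}
In both cases $w\in C^1(\R^2)$ depends continuously on $(h,\mu)$. Its $C^1$ distance to $\bar w^\rc$, respectively $\bar w^\rs$, is at most $C_0(\|h\|_{C^1}+|\mu|)$.
\end{prop}

\begin{proof}
(a) We apply the implicit function theorem to
\[
(v,\beta,c)\longmapsto\big(v-Nw-h-c,\ v(0)-U^\rc(0),\ \partial_1v(0)\big),
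\]
which acts on $C^1(D^\rc)\times\R^2$ and has parameters $(h,\mu)$. This map is of class $C^1$, and it vanishes at $(U^\rc,0,0)$ when $(h,\mu)=0$. Its derivative there is a compact perturbation of the identity, since $N:C^0\to C^1$ is compact. It is enough to show that the derivative is injective.

An element $(\varphi,\beta,c)$ of the kernel satisfies
\[
\varphi=N\big[f'(U^\rc)\varphi+\beta y_1f(U^\rc)\big]+c,\qquad \varphi(0)=\partial_1\varphi(0)=0 .
\]
This formula extends $\varphi$ to a smooth function on $\R^2$. In polar coordinates, write $\varphi=\sum_{m\ge0}\varphi_m(\rho)\cos m\vartheta$. The mode $\varphi_0$ is a regular solution of $\varphi_0''+\varphi_0'/\rho+f'(U^\rc)\varphi_0=0$ with $\varphi_0(0)=0$, so it vanishes.

For $m\ge1$, the mode $\varphi_m$ is $O(\rho^m)$ near the origin and is a multiple of $\rho^{-m}$ for large $\rho$. The function $Z=-(U^\rc)'>0$ solves the homogeneous equation for $m=1$. Hence $\zeta_m=\varphi_m/Z$ satisfies
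\begin{equation}\label{modes}
(\rho Z^2\zeta_m')'-\frac{m^2-1}{\rho}Z^2\zeta_m=
\begin{cases}-\beta\rho^2Zf(U^\rc),&m=1,\\ 0,&m\ge2.\end{cases}
\end{equation}
For $m\ge2$, the function $\zeta_m$ tends to zero at $0$ and at $\infty$, so it vanishes by the maximum principle. For $m=1$, the function $\rho Z^2\zeta_1'$ tends to zero at the origin and vanishes for large $\rho$. Integrating \eqref{modes} gives $\beta=0$. Then $\zeta_1$ is constant, and $\zeta_1(0)=\partial_1\varphi(0)/Z'(0)=0$. Thus $\varphi=0$ and $c=0$.

(b) We argue in the same way, with unknowns $(v,c)$. The normalisation is now that $v-U^\rs$ has mean zero on $|y|=1/2$. An element of the kernel satisfies $\varphi=N[g'(U^\rs)\varphi]+c$, and it extends to a smooth function on $\R^2$ that is harmonic in $B_1$. By the normalisation $\varphi_0=0$ for $\rho<1$, and hence everywhere.

Let $Z=-(U^\rs)'$, which equals $K/\rho$ for $\rho<1$ and $1/\rho$ for $\rho>2$. Then \eqref{modes} holds with $\beta=0$, and $\zeta_m=O(\rho^{m+1})$ at the origin. As before, $\zeta_m=0$ for $m\ge2$. The function $\zeta_1$ is constant and vanishes at the origin, so it is zero.

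In both cases the solution is a $C^1$ function of $(h,\mu)$. The remaining assertions follow after decreasing $d_0$.
\end{proof}

\section{Construction of a Shielded Vortex and Outer Estimates}\label{sec4}

\subsection{The Green's function}
The function $\mathcal G(s)$ is the Legendre function $Q_{1/2}(1+s/2)$. Near $s=0$ it has the form $-\frac12\mathcal G_1(s)\log s+\mathcal G_0(s)$, with $\mathcal G_0,\mathcal G_1$ analytic and $\mathcal G_1(0)=1$. Therefore, near the diagonal,
\begin{equation}\label{near}
G(x,x')=A_1(x,x')\log\frac1{|x-x'|}+A_0(x,x'),\qquad A_1(x,x)=\frac r{2\pi},
\end{equation}
with $A_0,A_1$ smooth.

Near infinity, $s^{3/2}\mathcal G(s)$ is an analytic function of $1/s$ with limit $\pi/2$. Therefore, for $x'$ in a compact subset of $\Pi$ and $|x-x'|$ bounded below,
\begin{equation}\label{far}
|G|+|\nabla_x^2G|+(1+|x|)^3\,r^{-1}|\nabla_xG|\le C,
\end{equation}
and the same bound holds for $\nabla_{x'}G$ in place of $G$.

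\subsection{The shielded vortex}
In the rest of this section $K>1$ is fixed, and the parameters $a,p,q$ range over a fixed compact subset of $(0,\infty)$. Let $\kappa\ne0$ be small, with sign $\sigma$. We set
\[
P=(a,0),\qquad \ve=e^{-p/|\kappa|},\qquad \delta=\ve\,e^{-q/(K|\kappa|)} .
\]
As $\kappa\to0$, both $\ve$ and $\delta/\ve$ are smaller than any power of $|\kappa|$, while $|\kappa\log\delta|\le C$.

Let $\mathcal W_\kappa$ be the set of pairs $\mathbf w=(w^\rc,w^\rs)$ of Lipschitz functions on $\R^2$, supported in $D^\rc$ and $D^\rs$ respectively, such that
\begin{equation}\label{W}
\Lip(w^\rc-\bar w^\rc)\le\kappa^2,\qquad \Lip(w^\rs-\bar w^\rs)\le|\kappa| .
\end{equation}
This set is convex, and it is compact in the uniform norm. The \emph{shielded vortex} with these data is
\begin{equation}\label{vortex}
\omega=\omega_\delta+\omega_\ve
=\frac{\kappa}{a\delta^2}\,w^\rc\Big(\frac{x-P}\delta\Big)+\frac{\kappa}{a\ve^2}\,w^\rs\Big(\frac{x-P}\ve\Big),
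\qquad \psi=\int_\Pi G(\cdot,x')\,\omega(x')\dd x' .
\end{equation}
All estimates below are uniform in $a,p,q$ and $\mathbf w$ as $\kappa\to0$.

Write $\rho=|x-P|$, and $\rho_\lambda=\rho+\lambda$ for $\lambda\in\{\delta,\ve\}$. We compare $\psi$ with the planar potentials $\Lambda_\lambda=aN\omega_\lambda$. We denote these by $\bar\Lambda_\lambda$ when $\mathbf w=(\bar w^\rc,\bar w^\rs)$. Their sum is the radial function
\begin{equation}\label{Lambda}
\Lambda=\bar\Lambda_\delta+\bar\Lambda_\ve=\sigma(p+q)+\kappa\,U^\rc\Big(\frac{x-P}\delta\Big)+\kappa\,(N\bar w^\rs)\Big(\frac{x-P}\ve\Big).
\end{equation}
The last term is constant for $\rho\le\ve$. The function $\sigma\Lambda$ decreases with $\rho$, and $|\kappa|\le\rho|\nabla\Lambda|\le K|\kappa|$ for $\rho\ge\delta$. Moreover,
\begin{equation}\label{values}
\sigma\Lambda=
\begin{cases}
p+q+O(\kappa),&\rho\le2\delta,\\
p+O(\kappa),&\ve/2\le\rho\le3\ve,\\
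|\kappa|\log(1/\rho),&\rho\ge2\ve .
\end{cases}
\end{equation}

The accuracy of this approximation is measured by the following lemma.

\begin{lemma}\label{field}
There is $\rho_1>0$ such that, for small $\kappa$, for $\rho\le\rho_1$ and $i=1,2$,
\begin{equation}\label{error}
|\psi-\Lambda|\le C|\kappa|,\qquad
|\nabla^i(\psi-\Lambda)|\le C|\kappa|\,\rho_\delta^{-i}\big(|\kappa|+\rho_\delta|\log\rho_\delta|\big),
\end{equation}
and
\begin{equation}\label{grad}
\frac{|\kappa|}{2\rho}\le|\nabla\psi|\le\frac{2K|\kappa|}\rho\qquad\text{for }\delta\le\rho\le\rho_1 .
\end{equation}
For each fixed $\rho_0>0$ we also have
\begin{equation}\label{outside}
|\psi|+|\nabla^2\psi|+(1+|x|)^3\,r^{-1}|\nabla\psi|\le C|\kappa|\qquad\text{for }\rho\ge\rho_0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{near}, we have $\psi=\sum_\lambda(\Lambda_\lambda+E_\lambda)$, where
\[
E_\lambda(x)=\int\Big[\Big(A_1(x,x')-\frac a{2\pi}\Big)\log\frac1{|x-x'|}+A_0(x,x')\Big]\omega_\lambda(x')\dd x' .
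\]
We claim that
\begin{equation}\label{E}
|E_\lambda|\le C|\kappa|,\qquad |\nabla^iE_\lambda|\le C|\kappa|\,\rho_\lambda^{1-i}|\log\rho_\lambda| .
\end{equation}
On the support of $\omega_\lambda$ we have $|A_1-a/2\pi|\le C\rho_\lambda$, and $\|\omega_\lambda\|_{L^1}\le C|\kappa|$. If $\rho\ge4\lambda$, then $|x-x'|$ is comparable to $\rho$, and \eqref{E} follows by differentiating under the integral.

If $\rho\le4\lambda$, put $x=P+\lambda y$ and $x'=P+\lambda y'$. Then $A_1-a/2\pi=\lambda\tilde A(y,y')$, where $\tilde A$ and its derivatives are uniformly bounded. With $w$ denoting the corresponding density,
\[
E_\lambda=\frac\kappa a\int\Big[\lambda\tilde A(y,y')\Big(\log\frac1\lambda+\log\frac1{|y-y'|}\Big)+A_0\Big]w(y')\dd y' .
\]
Since $w$ is Lipschitz, the first two $y$-derivatives of this expression are $O(|\kappa|\lambda|\log\lambda|)$. This proves \eqref{E}.

Next, let $d_\delta=\kappa^2$ and $d_\ve=|\kappa|$. By \eqref{W} and the usual bounds for the potential of a Lipschitz function with compact support,
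\begin{equation}\label{dev}
|\Lambda_\lambda-\bar\Lambda_\lambda|\le Cd_\lambda|\kappa\log\lambda|\le C|\kappa|,\qquad
|\nabla^i(\Lambda_\lambda-\bar\Lambda_\lambda)|\le Cd_\lambda|\kappa|\,\rho_\lambda^{-i}.
\end{equation}
Adding \eqref{E} and \eqref{dev} gives \eqref{error}. After decreasing $\rho_1$, the bounds on $|\nabla\Lambda|$ give \eqref{grad}. Finally, \eqref{outside} follows from \eqref{far}.
\end{proof}

\subsection{The vortex in a background flow}
Given a total stream function $\Psi$ defined near $P$, we introduce the data of the two inner problems,
\begin{equation}\label{h}
\begin{aligned}
h^\rc(y)&=\kappa^{-1}\Psi(P+\delta y)-Nw^\rc(y)-\mathrm{const},&&y\in D^\rc,\\
h^\rs(y)&=\kappa^{-1}\Psi(P+\ve y)+K\log|y|-Nw^\rs(y)-\mathrm{const},&&y\in D^\rs .
\end{aligned}
\end{equation}
The constants are chosen so that both functions vanish at $y=(1,0)$. We also define
\begin{equation}\label{TR}
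\mathcal T=\big(\mathcal T^\rc(h^\rc,\delta/a),\ \mathcal T^\rs(h^\rs,\ve/a)\big),\qquad
\mathcal R=\frac{a^3}{\pi|\kappa|}\int_\Pi\frac\omega r\,\partial_r\Psi\dd x .
\end{equation}
The number $\mathcal R$ measures the failure of the vortex to stay in place.

\begin{prop}\label{one}
Fix $0<\rho_0\le\rho_1$ and let $B=\overline{B_{\rho_0}(P)}$. Let $\Psi=\Phi+\psi$, where $\Phi$ ranges over a bounded subset of $C^2(B)$. Then the following holds as $\kappa\to0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The pair $\mathcal T$ is well defined and satisfies both inequalities in \eqref{W} strictly.
\item $\mathcal R=p+Kq+2\sigma a\,\partial_r\Phi(P)+o(1)$.
\item In $\overline{B_\delta(P)}$ the function $\Psi$ has exactly one critical point. It is a nondegenerate extremum, with value $\Phi(P)+\sigma(p+q)+o(1)$.
\item If $|\nabla\Phi|$ is uniformly bounded below on $B$, then $\Psi$ has exactly one more critical point in $B$. It is a nondegenerate saddle, with value $\Phi(P)+o(1)$. If $\Phi$ is constant, there is no other critical point in $B$.
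\item On the set $\{x\in B:\rho\ge3\ve,\ |\psi(x)|\ge\eta\}$ we have $|\nabla\Psi|\to\infty$ uniformly.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Up to a constant, $h^\rc$ is the rescaling of $\kappa^{-1}(\Phi+E_\delta+E_\ve+\Lambda_\ve)$. Since $|\nabla\Lambda_\ve|\le C|\kappa|/\ve$, the estimate \eqref{E} gives
\[
\|h^\rc\|_{C^1}\le C\big(\delta/|\kappa|+\delta|\log\delta|+\delta/\ve\big)\le C|\kappa|^3 .
\]
We have $\bar\Lambda_\delta=-K\kappa\log\rho$ for $\rho\ge\delta$. So, up to a constant, $h^\rs$ is the rescaling of $\kappa^{-1}(\Phi+E_\delta+E_\ve+\Lambda_\delta-\bar\Lambda_\delta)$. By \eqref{E} and \eqref{dev},
\[
\|h^\rs\|_{C^1}\le C\big(\ve/|\kappa|+\ve|\log\ve|+\kappa^2\big)\le C\kappa^2 .
\]
The claim now follows from Proposition \ref{inner}.

(ii) On the support of $\omega_\lambda$ we have $|1/r-1/a|\le C\lambda$ and $|\nabla\Psi|\le C|\kappa|/\lambda$. Hence
\[
\mathcal R=\frac{a^2}{\pi|\kappa|}\int\omega\,(\partial_r\Phi+\partial_r\psi)\dd x+O(\kappa).
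\]
Since $\int\omega=2\pi\kappa/a+O(\kappa^2)$, the term containing $\Phi$ equals $2\sigma a\,\partial_r\Phi(P)+o(1)$.

For the other term we use the symmetry of $G$. The operator $\partial_r+\partial_{r'}$ annihilates $\log|x-x'|$, and \eqref{near} gives $(\partial_r+\partial_{r'})A_1=1/2\pi+O(\ve)$ on the support of $\omega(x)\omega(x')$. Therefore
\begin{align*}
\int\omega\,\partial_r\psi\dd x
&=\frac12\iint\omega(x)\omega(x')\,(\partial_r+\partial_{r'})G\dd x\dd x'\\
&=\frac1{4\pi}\iint\omega(x)\omega(x')\log\frac1{|x-x'|}\dd x\dd x'+O(\kappa^2)
=\frac1{2a}\int\omega\,(\Lambda_\delta+\Lambda_\ve)\dd x+O(\kappa^2).
\end{align*}
By \eqref{dev} and \eqref{values}, the last expression equals
\[
\frac{\pi|\kappa|}{a^2}\big[K(p+q)+(1-K)p\big]+O(\kappa^2)=\frac{\pi|\kappa|}{a^2}(p+Kq)+O(\kappa^2).
\]
This proves (ii).

(iii) By \eqref{Lambda} and \eqref{error}, the gradient of $y\mapsto\kappa^{-1}\Psi(P+\delta y)$ tends to $\nabla U^\rc$ in $C^1(\overline{B_1})$. The only zero of $\nabla U^\rc$ is the nondegenerate maximum at the origin. The critical value is given by \eqref{values}.

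(iv) If $\Phi$ is constant, the claim follows from \eqref{grad}. In the other case, a critical point with $\rho\ge\delta$ satisfies $|\nabla\psi|=|\nabla\Phi|$. By \eqref{grad}, it lies in the annulus $|\kappa|/L<\rho<L|\kappa|$ for a fixed large $L$. Put $x=P+|\kappa|y$ in this annulus. By \eqref{values} and \eqref{error},
\[
\nabla\Psi(P+|\kappa|y)-\Big(\nabla\Phi(P)-\sigma\frac y{|y|^2}\Big)\longrightarrow0\qquad\text{in }C^1 .
\]
The field in brackets has exactly one zero, at $y=\sigma\nabla\Phi(P)/|\nabla\Phi(P)|^2$, and its Jacobian determinant is negative. So $\Psi$ has exactly one critical point in the annulus, and it is a nondegenerate saddle. At this point $\psi=O(\kappa\log|\kappa|)$.

(v) On this set $\rho\le e^{-\eta/(2|\kappa|)}$, by \eqref{values} and \eqref{error}. It remains to use \eqref{grad}.
\end{proof}

\section{Inductive Gluing Scheme}\label{sec5}

In this section and the next, $W>0$ and $k=\max\mathcal V+M$. We construct a compact family of approximate solutions, all of which have the required pattern.

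For $0\le j\le n$, the data of a \emph{family of order $j$} are the following. First, for each $i\le j$ there are constants $K_i>1$, $\kappa_i\ne0$ and $q_i^-\in(0,\eta)$, where $\kappa_i$ has the sign of $b_i^*-s_i^*$. They define the compact convex set
\[
\mathcal X_j=\prod_{i=1}^j\,[s_i^*-\eta,s_i^*+\eta]\times[b_i^*-\eta,b_i^*+\eta]\times[q_i^-,\eta]\times\mathcal W_{\kappa_i},
\]
whose points we write as $\xi=(s_i,b_i,q_i,\mathbf w_i)_{i\le j}$. Second, there are continuous functions $a_i:\mathcal X_j\to(0,\infty)$.

For $\xi\in\mathcal X_j$, let $\omega_i,\psi_i$ be the shielded vortex \eqref{vortex} with parameters $K_i,\kappa_i,a_i(\xi),q_i,\mathbf w_i$ and
\[
p_i=|b_i-s_i|-q_i\ge7\eta .
\]
We require that $4\delta_i<\ve_i$, and that the discs $\mathcal D_i=\overline{B_{3\ve_i}(P_i)}$ be pairwise disjoint and contained in $\Pi$. We set
\[
\Psi_\xi=k-\frac W2r^2+\sum_{i=1}^j\psi_i ,
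\]
and we denote by $\mathcal T_i(\xi)$ and $\mathcal R_i(\xi)$ the quantities \eqref{TR} for the $i$-th vortex and the total stream function $\Psi_\xi$.

By interpolation, $\omega_i$ depends continuously on $\xi$ in $C^{1/2}$. Hence $\Psi_\xi$ is continuous with values in $C^2_{\rm loc}(\Pi)$, and its velocity field is jointly continuous on $\mathcal X_j\times\R^3$.

We call the family \emph{good} if the following conditions hold for every $\xi\in\mathcal X_j$ and $i\le j$.
\begin{enumerate}[label=(G\arabic*)]
\item The function $\Psi_\xi$ has exactly $2j$ critical points, all nondegenerate. They are $j$ saddles with values $\mathsf s_i(\xi)$ and $j$ extrema with values $\mathsf b_i(\xi)$, where $|\mathsf s_i-s_i|<\eta$ and $|\mathsf b_i-b_i|<\eta$. The speed $r^{-1}|\nabla\Psi_\xi|$ does not vanish on the axis, and it is at least $C^{-1}|x|^{-3}$ for large $|x|$, uniformly in $\xi$.
\item If $j\ge1$, a component of $\{\Psi_\xi=0\}$ bounds a closed disc $\Omega_\xi\subset\Pi$. Its interior contains the discs $\mathcal D_i$ and all critical points except the first saddle, which lies outside. The Reeb tree of $\Psi_\xi|_{\Omega_\xi}$ is $T_j$, with the labels $s_i^*,b_i^*$ replaced by $\mathsf s_i,\mathsf b_i$.
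\item On $\mathcal D_i$ we have $|\Psi_\xi-b_i^*|<3\eta$. At every point of the line $z=0$ where $|\Psi_\xi-s_l^*|\le\eta$ for some $l>j$, we have $|r\,\partial_r\Psi_\xi|>M$.
\item The pair $\mathcal T_i(\xi)$ is defined and satisfies the inequalities of $\mathcal W_{\kappa_i}$ strictly.
\item We have $\mathcal R_i(\xi)>0$ if $q_i=\eta$, and $\mathcal R_i(\xi)<0$ if $q_i=q_i^-$.
\end{enumerate}
By \eqref{eta} and (G1), the critical values are distinct, lie within $2\eta$ of their targets, and depend continuously on $\xi$. Condition (G3) says that the flow is fast wherever a later vortex will be placed.

The next proposition is the main step of the proof.

\begin{prop}\label{family}
There is a good family of order $n$.
\end{prop}

\begin{proof}
The uniform stream $k-Wr^2/2$ is a good family of order $0$. Indeed, at the points considered in (G3) we have $|r\,\partial_r\Psi|=2(k-\Psi)\ge2(M-\eta)>M$.

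Suppose that a good family of order $j-1$ is given, and write $\Phi=\Psi_\xi$ for $\xi\in\mathcal X_{j-1}$. We drop the index $j$ from the parameters of the new vortex. Let $\sigma$ be the sign of $b_j^*-s_j^*$.

\medskip
\noindent\textbf{Step 1: Position of the new vortex.}
For $|s-s_j^*|\le\eta$ we look for a point $P=(a,0)$ such that
\begin{equation}\label{position}
\Phi(P)=s,\qquad \tau:=-\sigma\,\partial_r\Phi(P)>0 .
\end{equation}
If $j=1$, then $\sigma=1$, and we take $a=\sqrt{2(k-s)/W}$.

If $j\ge2$, the value $s$ is attained at an interior point of the edge $e_j$ of the Reeb tree of $\Phi$. This point is a regular closed level curve $\gamma\subset\Omega_\xi$. The disc $\Omega_\xi$ is symmetric about the line $z=0$, because its mirror image is also bounded by a component of $\{\Phi=0\}$, contains $P_1$ and has the same area. The reflection therefore induces an automorphism of the labelled tree. This automorphism is the identity, since the vertices have distinct labels.

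Hence $\gamma$ is a symmetric Jordan curve, and it crosses the line $z=0$ at exactly two points. At these points $\nabla\Phi$ is parallel to $e_r$, and it points into $\gamma$ at both or out of $\gamma$ at both. So exactly one of them satisfies \eqref{position}. Regular level curves persist under small perturbations and stay on the same edge, so $a$ is a continuous function of $(\xi,s)$.

In both cases (G3) gives $a\tau>M$ and $P\notin\mathcal D_i$ for $i<j$.

\medskip
\noindent\textbf{Step 2: Choice of the constants.}
By compactness, $a$ and $\tau$ stay in a compact subset of $(0,\infty)$. We first choose $K>1$ and then $q^-\in(0,\eta)$ such that
\begin{equation}\label{choice}
(K-1)\eta>2\max a\tau,\qquad (K-1)q^-<M/2 .
\end{equation}
Next we fix $\rho_0\le\rho_1$, independent of $(\xi,s)$, such that $B=\overline{B_{\rho_0}(P)}\subset\Pi$ misses the earlier discs $\mathcal D_i$ and
\begin{equation}\label{ball}
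|\Phi-s|<\eta,\qquad |\nabla\Phi|\ge\tau/2\qquad\text{on }B .
\end{equation}
Finally we add the shielded vortex, with $\kappa$ of sign $\sigma$, and set $\Psi=\Phi+\psi$. We show that the new family is good when $|\kappa|$ is small enough. Note that $s+\sigma(p+q)=b$.

\medskip
\noindent\textbf{Step 3: The region outside $B$.}
Here $\psi$ tends to zero in the sense of \eqref{outside}. By (G1) and compactness, $(1+|x|)^3r^{-1}|\nabla\Phi|$ is uniformly bounded below away from the critical points of $\Phi$. Hence the critical points of $\Psi$ outside $B$ are small perturbations of those of $\Phi$, and the lower bounds on the speed persist.

For $i<j$, conditions (G4), (G5) and the first part of (G3) are strict inequalities on compact sets. They involve only the $C^1$ restriction of the stream function to $\mathcal D_i$, on which they depend continuously. So they persist as well.

The second part of (G3) persists outside $B$ for the same reason. Indeed, for $l>j$ the set of pairs $(\xi,r)$ with $|\Phi(r,0)-s_l^*|\le2\eta$ is compact, because $\Phi(r,0)$ stays away from $s_l^*$ as $r\to0$ and as $r\to\infty$.

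\medskip
\noindent\textbf{Step 4: The region $B$.}
By Proposition \ref{one} (iii) and (iv), the function $\Psi$ has exactly two critical points in $B$. They are a saddle with value $s+o(1)$ and an extremum with value $b+o(1)$. This completes (G1). Condition (G4) for the new vortex is Proposition \ref{one} (i).

By \eqref{values} and \eqref{error}, we have $|\Psi-b|\le q+o(1)$ on $\mathcal D_j$. Since $q\le\eta$ and $|b-b_j^*|\le\eta$, this gives the first part of (G3).

Now suppose that $|\Psi(x)-s_l^*|\le\eta$ at a point $x\in B$ of the line $z=0$, for some $l>j$. Then $x\notin\mathcal D_j$, and $|\psi(x)|\ge\eta$ by \eqref{ball} and \eqref{eta}. Since $\partial_z\Psi(x)=0$, Proposition \ref{one} (v) gives $|r\,\partial_r\Psi(x)|>M$. This completes (G3).

Finally, Proposition \ref{one} (ii) yields
\[
\mathcal R_j=|b-s|+(K-1)q-2a\tau+o(1),
\]
where $8\eta\le|b-s|\le M$ and $a\tau>M$. By \eqref{choice}, this is at least $8\eta+o(1)$ for $q=\eta$, and at most $-M/2+o(1)$ for $q=q^-$. This is (G5).

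\medskip
\noindent\textbf{Step 5: The Reeb tree.}
Let $j=1$. Then $\Psi<0$ on $\partial B$, the saddle has a negative value, and $\Psi>0$ on $\mathcal D_1$. So $B\cap\{\Psi\ge0\}$ is a compact subset of the interior of $B$ whose only critical point is a maximum. It is therefore a disc with Reeb tree $T_1$.

Let $j\ge2$. Take a cut-off function $\chi$, independent of $\kappa$, which vanishes on $B_{\rho_0/2}(P)$ and equals $1$ outside $B$. By \eqref{outside}, the function $\tilde\Psi=\Phi+\chi\psi$ tends to $\Phi$ in $C^2$. So it has a closed level curve at level $0$ near $\partial\Omega_\xi$, bounding a disc on which its Reeb tree is $T_{j-1}$, with slightly different labels.

Let $\mathcal A$ be the component of $\{|\tilde\Psi-s|\le2\eta\}$ containing $P$. It is an annulus without critical points of $\tilde\Psi$, and it corresponds to a segment of the edge $e_j$. By \eqref{ball}, it contains $B$ in its interior. Since $\Psi=\tilde\Psi$ outside $B$, the two Reeb trees differ only over $\mathcal A$.

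On $\mathcal A$ the function $\Psi$ has one saddle and one extremum. Its Reeb tree there consists of one vertex of degree three, joined to the two boundary curves and to the extremum. The value at the saddle lies between the two boundary values. So the segment of $e_j$ is kept, and a new edge is attached to it at the label $\mathsf s_j$ and ends at the label $\mathsf b_j$. By Lemma \ref{tree}, the result is $T_j$. This proves (G2) and completes the induction.
\end{proof}

\section{Solving the Reduced Problem}\label{sec6}

We now find an exact solution in the good family of order $n$. Write $[t]$ for the point of the relevant parameter interval that is closest to $t$, and define $\mathcal M:\mathcal X_n\to\mathcal X_n$ by
\[
\mathcal M(\xi)=\Big(\big[s_i-(\mathsf s_i(\xi)-s_i^*)\big],\ \big[b_i-(\mathsf b_i(\xi)-b_i^*)\big],\ \big[q_i-\mathcal R_i(\xi)\big],\ \mathcal T_i(\xi)\Big)_{i\le n}.
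\]
By (G4), this map takes values in $\mathcal X_n$. It is continuous, and $\mathcal X_n$ is compact and convex. By Schauder's theorem it has a fixed point $\xi$.

By (G1) and (G5), each of the quantities $\mathsf s_i-s_i^*$, $\mathsf b_i-b_i^*$ and $\mathcal R_i$ is positive when the corresponding parameter is at the upper end of its interval, and negative when it is at the lower end. So no parameter of the fixed point lies at an endpoint, and
\begin{equation}\label{fixed}
\mathsf s_i=s_i^*,\qquad \mathsf b_i=b_i^*,\qquad \mathcal R_i=0,\qquad \mathbf w_i=\mathcal T_i(\xi)\qquad(1\le i\le n).
\end{equation}

It remains to remove the multipliers $\beta$. We drop the index $i$ in the next lemma, and write $\Psi=\Psi_\xi$ and $\mu=\delta/a$.

\begin{lemma}\label{multiplier}
Suppose that $\mathbf w=\mathcal T$. Then there are constants $c,c'$ such that
\begin{align}
\omega&=\frac{\kappa r}{a^2\ve^2}\;g\Big(\frac\Psi\kappa+c\Big)&&\text{in }P+\ve D^\rs,\label{shieldeq}\\
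\omega&=\frac{\kappa}{a\delta^2}\Big[\frac ra+\frac\beta{2\mu}\Big(\frac ra-\frac ar\Big)\Big]f\Big(\frac\Psi\kappa+c'\Big)&&\text{in }P+\delta D^\rc.\label{coreeq}
\end{align}
Moreover, $\mathcal R=-c_0\beta$ for some $c_0>0$.
\end{lemma}

\begin{proof}
Comparing \eqref{h} with Proposition \ref{inner}, we see that each inner solution $v$ differs by a constant from the corresponding rescaling of $\Psi/\kappa$. In the core we have $r/a=1+\mu y_1$, and so
\[
\frac1{2\mu}\Big(\frac ra-\frac ar\Big)=\frac{y_1(2+\mu y_1)}{2(1+\mu y_1)} .
\]
In the shield we have $r/a=1+(\ve/a)y_1$. This gives \eqref{shieldeq} and \eqref{coreeq}.

In the shield, $r^{-1}\omega\,\partial_r\Psi$ is the $r$-derivative of a function that is constant near each of the two boundary circles. Its integral is therefore zero. In the core we integrate by parts and obtain
\[
\int\frac\omega r\,\partial_r\Psi\dd x
=\frac{\kappa^2}{a^2\delta^2}\int\Big[1+\frac\beta{2\mu}\Big(1-\frac{a^2}{r^2}\Big)\Big]\,\partial_r\,\mathsf f\Big(\frac\Psi\kappa+c'\Big)\dd x
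=-\frac{\kappa^2\beta}{\mu\delta^2}\int\mathsf f\Big(\frac\Psi\kappa+c'\Big)\frac{\mathrm{d}x}{r^3},
\]
with all integrals taken over $P+\delta D^\rc$. The last integral is positive because $v(0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{fixed} and Lemma \ref{multiplier}, all the multipliers vanish. Thus, in each of the $2n$ disjoint sets $P_i+\delta_iD^\rc$ and $P_i+\ve_iD^\rs$, the quotient $\omega/r$ is a smooth function of $\Psi$, where now $\omega=\sum_i\omega_i$. The vorticity vanishes near the boundaries of these sets and outside them.

Since
\[
-\partial_r^2\Psi+r^{-1}\partial_r\Psi-\partial_z^2\Psi=r\omega ,
\]
elliptic regularity gives $\Psi\in C^\infty(\Pi)$ and $\omega\in C_c^\infty(\Pi)$. Equation \eqref{hicks} holds locally with $F=0$. By Section \ref{reduction}, we obtain a smooth solution of \eqref{euler} without swirl and of finite energy, travelling with velocity $We_z$.

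By (G2) and \eqref{fixed}, the restriction of $\Psi$ to $\Omega=\Omega_\xi$ has the same labelled Reeb tree as $\phi$. Lemma \ref{equiv} provides the diffeomorphism $\Theta$. The statements on the support of the vorticity and on the remaining saddle are contained in (G1) and (G2).
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec7}

We take $W=0$ and $k=s_1^*$. Only the first vortex is treated differently. We freeze
\[
a_1=1,\qquad K_1=2,\qquad s_1=k,\qquad q_1=\eta,
\]
so that its only parameters are $b_1$ and $\mathbf w_1$. In the definition of a good family, we omit the first saddle from (G1) and (G2). We also replace (G5) for $i=1$ by the requirement that $\mathcal R_1(\xi)>0$ for all $\xi$.

We need the following property of a circular filament.

\begin{lemma}\label{loop}
Let $P=(1,0)$. The speed $r^{-1}|\nabla G(x,P)|$ does not vanish for $x\ne P$, including on the axis, and it is at least $C^{-1}|x|^{-3}$ for large $|x|$.
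\end{lemma}

\begin{proof}
Pairing $\theta$ with $\pi-\theta$ in the integral shows that $\mathcal G>0$ and $\mathcal G'<0$. Hence $\partial_zG\ne0$ when $r>0$ and $z\ne0$. On the line $z=0$ we have
\[
2\pi G=\sqrt r\;\mathcal G\big((r-1)^2/r\big)=\int_0^\pi\frac{\cos\theta\dd\theta}{|1-r^{-1}e^{i\theta}|}.
\]
The first expression has positive derivative for $r<1$. For $r>1$ we expand $(1-r^{-1}e^{\pm i\theta})^{-1/2}$ in the second expression. This gives a nonconstant power series in $1/r$ with nonnegative coefficients, so its derivative in $r$ is negative.

On the axis the speed equals $\frac12(1+z^2)^{-3/2}$. At infinity the velocity is that of the dipole $r^2/(4|x|^3)$, up to an error $O(|x|^{-4})$, and the speed of this dipole is at least $\frac14|x|^{-3}$.
\end{proof}

We first check that $\Psi=k+\psi_1$ is a good family of order $1$ when $\kappa_1>0$ is small. Fix $\rho_0\le\rho_1$, and apply Proposition \ref{one} with the constant background $\Phi=k$. In $B$ there is exactly one critical point, a maximum with value $b_1+o(1)$. Condition (G4) holds, and $\mathcal R_1=p_1+2\eta+o(1)>0$.

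The function $\omega_1/\kappa_1$ is bounded in $L^1$, its integral tends to $2\pi$, and its support shrinks to $P$. By \eqref{far} for $G$ and $\nabla_{x'}G$, it follows that
\[
(1+|x|)^3\,r^{-1}\big|\nabla\psi_1/\kappa_1-2\pi\nabla G(\cdot,P)\big|\longrightarrow0\qquad\text{uniformly outside }B .
\]
Lemma \ref{loop} now gives (G1). Outside $B$ we have $\Psi=k+o(1)$, so the second part of (G3) is void there. Inside $B$, conditions (G3) and (G2) follow as in Steps 4 and 5 of the proof of Proposition \ref{family}.

The induction step for $j\ge2$ did not use that $W>0$, and the inequality $\mathcal R_1>0$ persists by Step 3. So there is a good family of order $n$. We apply Schauder's theorem as in Section \ref{sec6}, omitting the frozen parameters $s_1$ and $q_1$. At the fixed point all critical values are the prescribed ones, and $\mathbf w_i=\mathcal T_i$ for every $i$. Moreover $\mathcal R_i=0$ for $i\ge2$, while $\mathcal R_1>0$.

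By Lemma \ref{multiplier}, we have $\beta_i=0$ for $i\ge2$ and $\beta_1<0$. As before, $\Psi$ and $\omega$ are smooth. In the first core, with the index dropped, we define the swirl by
\[
F=\frac\kappa\delta\sqrt{-\frac\beta\mu}\;\sqrt{\mathsf f\Big(\frac\Psi\kappa+c'\Big)},
\]
and we set $F=0$ elsewhere. Since $\sqrt{\mathsf f}$ is smooth and $F$ vanishes near the boundary of the core, we have $F\in C_c^\infty(\Pi)$. Furthermore,
\[
FF'=-\frac{\kappa\beta}{2\mu\delta^2}\,f\Big(\frac\Psi\kappa+c'\Big),
\]
so \eqref{coreeq} is exactly \eqref{hicks}, with
\[
H'=-\frac{\kappa}{a^2\delta^2}\Big(1+\frac\beta{2\mu}\Big)f\Big(\frac\Psi\kappa+c'\Big).
\]
Everywhere else \eqref{hicks} holds with $F=0$. By Section \ref{reduction}, the field \eqref{vel} is a smooth stationary solution of \eqref{euler} of finite energy, and its vorticity is supported in the tori generated by the discs $\mathcal D_i$. Conditions (G1) and (G2), together with Lemma \ref{equiv}, give the remaining assertions of Theorem \ref{thm2}. \qed

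\end{document}
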